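# Normalisers of transitive groups in quasipolynomial time, and a reduction of the general problem to code equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that normalisers and conjugacy of transitive permutation groups of degree $n$ can be computed in quasipolynomial time. For a group with $k$ orbits the time is $2^{k+O(\log^9 n)}$. For arbitrary permutation groups, we show that both problems are equivalent to code equivalence under quasipolynomial-time reductions. The main tool extends Babai's string isomorphism theorem from permutation modules to arbitrary linear representations of permutation groups over finite fields of small characteristic.

## 1. Introduction

The *normaliser problem* asks for generators of $N_H(G)$, given generators of $G,H\le S_n$. The *conjugacy problem* has a further input $G'\le S_n$ and asks for $\{h\in H:G^h=G'\}$.

*Code equivalence* asks whether two given subspaces of $\mathbb F_p^m$ differ by a permutation of the coordinates. The prime $p$ is part of the input, and we measure complexity in terms of $m+p$.

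### Previous results

The best general bound for normalisers and conjugacy is Wiebking's $2^{O(n)}$ [26]. Luks and Miyazaki [18] gave a polynomial-time algorithm when the nonabelian composition factors of $H$ are bounded.

Roney-Dougal and Siccha [22] obtained the bound $2^{O(\log^3 n)}$ for the normaliser problem when $G$ is primitive, and proposed imprimitive groups as the next case. Chang and Roney-Dougal [8] extended this to groups with $N_{S_n}(G)$ primitive. They also gave a quasipolynomial bound when $|G|<n^{1+\lfloor\log n\rfloor}$. These methods need either a small base and generating set, or a very specific socle. To our knowledge, no $2^{o(n)}$ bound was known for transitive groups.

Code equivalence is a special case of conjugacy, in which the groups are elementary abelian. Babai solved it in time $2^{m+o(m)}$ over a fixed field [3]. All known algorithms take exponential time in the worst case, and its hardness is used as a cryptographic assumption; see the survey [13].

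### New results

All our algorithms are deterministic.

**Theorem A.** *Let $G,G',H\le S_n$, and let $k$ be the largest number of orbits of $G$ that have a common length greater than $1$. Then $N_H(G)$ and $\{h\in H:G^h=G'\}$ can be computed in time*
$$2^{\,k+O(\log^9 n)}.$$
*In particular, both problems are solvable in quasipolynomial time for all transitive $G$, and in time $2^{n/2+o(n)}$ for all $G$.*

The next theorem shows that codes are the only obstacle to removing the factor $2^k$.

**Theorem B.** *The normaliser and conjugacy problems for arbitrary subgroups of $S_n$ can be solved in time $2^{O(\log^9 n)}$ using $n^{O(1)}$ queries to a code equivalence oracle. The queries have length $n^{O(1)}$ and are over fields $\mathbb F_p$ with $p\le n$.*

*Moreover, the following are equivalent under quasipolynomial-time Turing reductions:*

1. *the normaliser problem;*
2. *the normaliser problem with $H=S_n$;*
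3. *deciding whether two subgroups of $S_n$ are conjugate;*
4. *code equivalence.*

Thus the normaliser problem has a quasipolynomial-time solution if and only if code equivalence has one. We do not decide whether it does. Both theorems rest on the following result.

**Theorem C.** *Given $M\le S_n$, a representation $M\to \mathrm{GL}_d(p)$ and vectors $v,v'\in\mathbb F_p^d$, the set $\{g\in M:v^g=v'\}$ can be computed in time $2^{O(\log^9(n+d+p))}$.*

For permutation modules this is Babai's theorem [2], which we use as a black box. For groups with bounded nonabelian composition factors, vector stabilisers were treated in [18].

The exponent $9$ has not been optimised, and for primitive groups the bound of [22] remains better. Our proofs depend on the classification of finite simple groups.

### Method

We keep a group $M$ that contains the subgroup we want. It suffices to replace $M$ repeatedly by *any* proper subgroup that still contains it, since this can happen only polynomially often. Babai's algorithm supplies such a subgroup whenever we can find a suitable non-invariant colouring of an $M$-set of quasipolynomial size.

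For normalisers, the failure of $G$ to be normal in $M$ is detected at a single chief factor of $M$. We find a colouring in all cases but one, in which a subspace must be stabilised. That case is a problem about codes, and it can be solved when $G$ has few orbits.

Several ideas are borrowed. Working along a chief series with vector and subspace stabilisers follows [18]. The use of derivations for normalisers goes back to Glasby and Slattery [10]. The recursion on blocks and the dynamic programming over subsets in Section 4 adapt methods of Luks [15, 17].

## 2. Preliminaries

Groups act on the right, logarithms are to base $2$, and $n\ge2$. Permutation groups are given by polynomially many generators, and modules by the matrices of those generators. Every strict chain of subgroups of $S_n$ has length at most $\log n!\le n^2$.

For a set $C$ of group elements, put $\operatorname{Tr}_C(a,b)=\{g\in C:a^g=b\}$. If $C=Jg$ is a coset, then
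$$\operatorname{Tr}_C(a,b)=\operatorname{Tr}_J(a,b^{g^{-1}})\,g,$$
and this set is empty or a right coset of the stabiliser $J_a$. A coset is stored as generators and a representative. If a union $\bigcup J_ig_i$ is known to be a coset, then it equals $\langle J_i,\,g_ig_1^{-1}: i\ge 1\rangle g_1$.

### Algorithms that we quote

**(A1)** [14, 25] For permutation groups, the following can be computed in polynomial time:

- orders, membership, orbits, blocks and point stabilisers;
- kernels and preimages for permutation actions;
- $A\cap B$, when $A$ normalises $B$;
- a chief series refining a given normal series;
- the simple factors of a nonabelian chief factor, and coordinates on an elementary abelian section.

Any element can be written as a straight-line program in the generators, so representations can be evaluated.

Given a membership test for a subgroup of index $s$, we can find its generators, a transversal and the coset action with $(n+s)^{O(1)}$ tests and operations.

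**(A2)** [23] In time polynomial in $p$ and the dimensions over $\mathbb F_p$, we can find a maximal submodule and the endomorphism ring of a module. In the same time we can split a commutative semisimple algebra into fields, and factor polynomials over finite fields of characteristic $p$.

**(A3)** (Babai [2], with Helfgott's bound [12].) If $M\le S_n$ acts on a set $Y$, the subgroup preserving a given colouring of $Y$ can be computed in time $2^{O(\log^3(n+|Y|))}$. By colouring $Y\times Y$, the same holds for the stabiliser of a partition, where parts may be permuted. Cosets in $S_n$ can be intersected in time $2^{O(\log^3n)}$; see [16] for the reduction.

### Group theory that we quote

**(G1)** (Cameron [7], Maróti [19].) There is an absolute constant $c\ge3$ with the following property. Put
$$Q=n^{c\log n},$$
and let $P$ be primitive of degree at most $n$. If $|P|>Q$, then $P$ has a unique minimal normal subgroup, and its index is at most $Q$. This subgroup is $A_m^\ell$ with $9\le m\le n$, acting on $\ell$-tuples of $j$-subsets of an $m$-set.

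In particular, every nontrivial normal subgroup of a primitive group of degree at most $n$ has index at most $Q$.

**(G2)** (Pyber [21]; see also [11].) In a primitive group of degree at most $n$, the product of the orders of the abelian composition factors is at most $n^4$.

**(G3)** Every finite simple group is generated by two elements [1]. Every $6$-transitive subgroup of $S_m$ contains $A_m$ [7].

**(G4)** (Scott [24].) A subdirect product of nonabelian simple groups is a direct product of full diagonal subgroups, supported on the parts of a partition of the set of factors.

### Marked elements

**Lemma 2.1.** *Let $T=A/B$ be nonabelian simple, where $B\trianglelefteq A\le S_n$. Either $|T|\le Q$, or $T\cong A_m$ with $9\le m\le n$ and an isomorphism can be found in polynomial time.*

*Proof.* Take a point stabiliser chain $A=A^{(0)}\ge A^{(1)}\ge\cdots$, and let $j$ be least with $A^{(j)}B\ne A$. Then $[A:A^{(j)}B]\le[A^{(j-1)}:A^{(j)}]\le n$. This gives a faithful transitive action of $T$ of degree at most $n$, and hence a primitive one.

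Apply (G1). If $|T|>Q$, the natural action of $A_m$ can be recovered from its action on $j$-subsets in polynomial time [4]. ∎

If $|T|\le Q$, call all nonidentity elements of $T$ *marked*. Otherwise call the $3$-cycles marked. There are at most $Q$ marked elements, and they can be listed in time $Q^{O(1)}$. Isomorphisms preserve marked elements, because $\operatorname{Aut}(A_m)=S_m$ for $m\ge9$.

### Block modules

A *block module* for $M\le S_n$ is an $\mathbb F_pM$-module $V=\bigoplus_{b\in\mathcal B}V_b$, with $p$ dividing $|M|$, such that:

- $\mathcal B$ is an $M$-invariant partition of one orbit of $M$ on $\{1,\dots,n\}$, and $V_b^g=V_{b^g}$ for all $g\in M$;
- $|V_b|\le n^4$;
- the stabiliser $M_b$ induces a group of order at most $Q$ on $V_b$.

Such a module is a quotient of the permutation module $\mathbb F_p^Y$, where $Y=\bigsqcup_bV_b$ and $|Y|\le n^5$.

**Lemma 2.2.** *Given $M\le S_n$, we can find in polynomial time a chief series of $M$ and, for each abelian factor in it, an $M$-isomorphism with a subquotient of a block module.*

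*Proof.* Start with the partition into $M$-orbits, and refine it as follows until all parts are singletons. Choose a part $b$ of the current partition $\mathcal P$ with $|b|>1$, and put $\mathcal B=b^M$. Partition $b$ into at least two blocks that $M_b$ permutes primitively. Transport this partition to all members of $\mathcal B$. The result is an $M$-invariant refinement $\mathcal P'$ of $\mathcal P$.

For $b\in\mathcal B$, let $P_b$ be the primitive group induced by $M_b$ on the new parts inside $b$. Let $M(\mathcal P)$ denote the kernel of the action on $\mathcal P$. Then $M(\mathcal P)/M(\mathcal P')$ embeds $M$-equivariantly in $\prod_{b\in\mathcal B}P_b$.

Choose a chief series of one $P_b$ and transport it to the others. This is well defined because its terms are $M_b$-invariant. Pull back the products of corresponding terms to $M(\mathcal P)$. Doing this at every refinement gives a normal series of $M$. Each of its factors embeds equivariantly in a product $\prod_{b\in\mathcal B}F_b$, where the $F_b$ are corresponding chief factors of the $P_b$.

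Suppose that $F_b$ is nonabelian. The projection of our factor to $F_b$ is $M_b$-invariant, so it is trivial or onto. By (G4), the factor has no abelian composition factor.

Suppose that $F_b$ is abelian. Then $|F_b|\le n^4$ by (G2). If $|P_b|>Q$, the unique minimal normal subgroup of $P_b$ lies below $F_b$ and so acts trivially on it. In either case $M_b$ induces a group of order at most $Q$ on $F_b$. Hence $\bigoplus_bF_b$ is a block module.

Finally, refine the normal series to a chief series. ∎

**Corollary 2.3.** *Let $M\le S_n$. Every eigenvalue of an element of $M$ on an abelian chief factor of $M$ has multiplicative order at most $n^5$.*

*Proof.* By Lemma 2.2 and the Jordan–Hölder theorem, it is an eigenvalue of a permutation matrix of size at most $n^5$. ∎

## 3. Vector stabilisers

In this section $V=\mathbb F_p^d$ is a module for $M\le S_n$, and $\nu=n+d+p$.

**Lemma 3.1.** *Let $v\in V$. Suppose we are given $S\le M$ of index $s$ and a nonconstant $S$-invariant function $f$ on the orbit $v^M$, computable in time $\nu^{O(1)}$. Then we can find $M'$ with $M_v\le M'<M$ in time $2^{O(\log^3(\nu+s))}$.*

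*Proof.* Give the left coset $gS$ the colour $f(v^g)$. This colouring is well defined and nonconstant. Let $h\in M$ act by $gS\mapsto h^{-1}gS$, and use (A3) to compute the subgroup $M'$ preserving the colouring. It contains $M_v$. It is proper because $M$ is transitive on the cosets. ∎

To find $S$, we pass to subgroups of small index until a quotient module becomes one-dimensional over an extension field.

Let $W$ be an irreducible $\mathbb F_pL$-module. Then $E=\operatorname{End}_L(W)$ is a finite field, and we put $e(W)=\dim_EW$. This is also the dimension of each composition factor of $W\otimes\overline{\mathbb F}_p$.

**Lemma 3.2.** *Let $L\le S_n$ act irreducibly on $W$, with $\dim_{\mathbb F_p}W\le d$ and $e=e(W)\ge2$. In time $(\nu Q)^{O(1)}$ we can find $x\in\operatorname{End}_E(W)\setminus E$ with at most $d^3n^2Q$ conjugates under $L$.*

*Proof.* Write $\rho:L\to\mathrm{GL}_E(W)$ for the representation, and call the elements of $E$ scalars. As $e\ge2$, the group $\rho(L)$ is not scalar. In a chief series of $L$, let $K/K_0$ be the lowest factor with $\rho(K)$ not scalar. Since $K/K_0$ is a chief factor, the elements of $K$ that act as scalars are exactly those of $K_0$.

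If two conjugate matrices differ by a scalar factor $\zeta$, then $\zeta^e=1$, by taking determinants. Hence, for $y\in K\setminus K_0$,
$$|\rho(y)^L|\le e\,|(yK_0)^L|. \tag{1}$$

*Case 1: $K/K_0$ is nonabelian.* Let $yK_0$ be a marked element of one of its simple factors. All its conjugates are marked elements of simple factors, so there are at most $n^2Q$ of them. Take $x=\rho(y)$ and apply (1).

*Case 2: $K/K_0$ is abelian but $\rho(K)$ is not.* The preimage in $K$ of the centre of $\rho(K)$ is normal in $L$, contains $K_0$, and is not $K$. So it equals $K_0$.

Commutators in $\rho(K)$ are scalars. Thus, for $y,z\in K$,
$$\rho(z)^{-1}\rho(y)\rho(z)=\chi_y(z)\rho(y),$$
where $\chi_y:K\to E^*$ is a character. Elements $y$ in distinct cosets of $K_0$ give distinct characters, so the corresponding matrices $\rho(y)$ are linearly independent over $E$. Hence $|K/K_0|\le e^2$. By (1), for any $y\in K\setminus K_0$ the matrix $x=\rho(y)$ has at most $e^3$ conjugates.

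*Case 3: $\rho(K)$ is abelian.* The commutative algebra $\mathcal A=E[\rho(K)]$ is $L$-invariant and strictly contains $E$. If $\mathfrak r$ is its radical, then $W\mathfrak r$ is a proper $L$-submodule, so $\mathfrak r=0$. Thus $\mathcal A$ is a product of at most $e$ fields.

If there are at least two fields, take $x$ to be a primitive idempotent. Otherwise $\mathcal A$ is an extension of $E$ of degree at most $e$, on which $L$ acts by $E$-automorphisms, and we take any $x\in\mathcal A\setminus E$. In both cases $x$ has at most $e$ conjugates. ∎

**Lemma 3.3.** *Under the same hypotheses, in time $(\nu Q)^{O(1)}$ we can find $L_1\le L$ of index at most $d^3n^2Q$ and an irreducible $\mathbb F_pL_1$-quotient $W_1$ of $W$ with $e(W_1)\le e/2$.*

*Proof.* Take $x$ from Lemma 3.2 and let $L_1$ be its stabiliser under conjugation. The minimal polynomial $\mu$ of $x$ over $E$ has degree at least $2$.

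If $\mu$ is irreducible, put $D=W$ and $F=E[x]$. Otherwise take a proper factorisation $\mu=\mu_1\mu_2$. The nonzero maps $\mu_1(x)$ and $\mu_2(x)$ have product zero, so one of them has $E$-rank at most $e/2$. Let $D$ be its image, and put $F=E$.

In both cases $D$ is a nonzero $L_1$-quotient of $W$, the group $L_1$ acts $F$-linearly on $D$, and $\dim_FD\le e/2$. The module $D\otimes_{\mathbb F_p}\overline{\mathbb F}_p$ is a direct sum of $L_1$-modules of dimension $\dim_FD$, one for each embedding of $F$. So any irreducible $\mathbb F_pL_1$-quotient $W_1$ of $D$ has $e(W_1)\le e/2$. ∎

**Proof of Theorem C.** It suffices to compute stabilisers. Indeed, let $M\wr C_2\le S_{2n}$ act on $V\oplus V$. The stabiliser of $(v,v')$ has a generator that interchanges the summands if and only if $v'\in v^M$. Such a generator yields an element of $M$ taking $v$ to $v'$.

If $M$ fixes $v$, we are done. Otherwise we find $M'$ with $M_v\le M'<M$, replace $M$ by $M'$, and repeat at most $n^2$ times.

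*Step 1: descend to an affine line.* Let $W\ne0$ be the span of all $v^g-v$ with $g\in M$. It is the submodule generated by these differences for the generators $g$, so it can be computed.

Start with $L=M$ and a maximal submodule $W_0$ of $W$. Apply Lemma 3.3 to $W/W_0$ repeatedly, shrinking $L$ and enlarging $W_0$. After at most $\log d$ rounds, $W/W_0$ is an irreducible $L$-module with $e(W/W_0)=1$, and
$$[M:L]\le(d^3n^2Q)^{\log d}=2^{O(\log^3\nu)}.$$

The $L$-invariant affine space $(v+W)/W_0$ is now a line over $E=\operatorname{End}_L(W/W_0)$. Identify it with $E$. Then $g\in L$ acts as
$$a\mapsto\lambda(g)a+\tau(g),$$
where $\lambda:L\to E^*$ is a homomorphism.

Let $X\subseteq E$ be the image of $v^M$. It is $L$-invariant. It has at least two points, because its differences span $W/W_0$. Put $r=|\lambda(L)|$. We can compute $r$, since it divides $|L|$, whose prime factors are at most $n$.

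*Step 2: find $S\le L$ of index $\nu^{O(1)}$ and a nonconstant $S$-invariant function $f$ on $X$.* By linear algebra, decide whether $L$ fixes a point of the line.

Suppose that it does, and move the origin to that point. If $r=1$, take $S=L$ and $f(a)=a$. Otherwise choose a prime $\ell\mid r$ and take
$$S=\{g\in L:\lambda(g)^{r/\ell}=1\},\qquad f(a)=a^{r/\ell}.$$
Then $[L:S]=\ell\le n$. For $0\ne a\in X$ and $g\in L\setminus S$ we have $f(a^g)\ne f(a)$.

Suppose that $L$ fixes no point. Let $D\le(E,+)$ be the group of translations induced by $L$. If $D$ were zero, the group induced by $L$ would have order prime to $p$ and would fix the barycentre of an orbit. So $D\ne0$.

A minimal nonzero $L$-invariant subgroup of $D$ is a chief factor of $L$. Each $g\in L$ acts on it as multiplication by $\lambda(g)$, and so has $\lambda(g)$ as an eigenvalue. As $\lambda(L)$ is cyclic, Corollary 2.3 gives $r\le n^5$. We can therefore compute $\ker\lambda$, and hence $D$.

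Choose $D_1<D$ of index $p$. Let $S$ consist of the elements of $L$ that act as translations by $D_1$, and put $f(a)=a+D_1$. Then $[L:S]=rp$, and $f$ is nonconstant on the $D$-invariant set $X$.

*Step 3.* Pull $f$ back to $v^M$ and apply Lemma 3.1. Since $[M:S]=2^{O(\log^3\nu)}$, we obtain $M'$ in time $2^{O(\log^9\nu)}$. ∎

## 4. Subspaces invariant under a normal subgroup

Fix a block module $V=\bigoplus_{b\in\mathcal B}V_b$ for $M\le S_n$. For $I\subseteq\mathcal B$, put $V_I=\bigoplus_{b\in I}V_b$, and let $U_I$ be the projection of a subspace $U$ to $V_I$. For disjoint $I,O\subseteq\mathcal B$, put
$$U_{O|I}=U_{I\cup O}\cap V_O.$$
Suppose $g\in M$ takes $I$, $O$ and $U_{I\cup O}$ to $I'$, $O'$ and $U'_{I'\cup O'}$. Then it takes $U_I$ to $U'_{I'}$ and $U_{O|I}$ to $U'_{O'|I'}$. Once these necessary conditions hold, what remains is a vector problem.

**Lemma 4.1.** *Suppose that every element of a given coset $C\subseteq M$ takes $(I,O,U_I,U_{O|I})$ to $(I',O',U'_{I'},U'_{O'|I'})$. Then $\operatorname{Tr}_C(U_{I\cup O},U'_{I'\cup O'})$ can be computed in time $2^{O(\log^9n)}$.*

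*Proof.* Write $C=Jg$ and apply $g^{-1}$ to the primed objects. We may then assume that $C=J$ and that the two quadruples are equal and $J$-invariant.

Modulo $U_{O|I}$, the subspaces $U_{I\cup O}$ and $U'_{I\cup O}$ are the graphs of linear maps
$$\varphi,\varphi'\in\operatorname{Hom}(U_I,\,V_O/U_{O|I}).$$
This space is a $J$-module of dimension $n^{O(1)}$, and the required set is $\operatorname{Tr}_J(\varphi,\varphi')$. Apply Theorem C. ∎

In the next proposition, large alternating groups cause no difficulty. They are covered by a normal subgroup that is already known to fix the subspace.

**Proposition 4.2.** *Let $R\trianglelefteq J\le M$, and let $O\subseteq\mathcal B$ be a $J$-invariant set on which $R$ is transitive. Let $U\le V_O$ be $R$-invariant. For any $U'\le V$ and $g\in M$, we can compute $\operatorname{Tr}_{Jg}(U,U')$ in time $2^{O(\log^9n)}$.*

*Proof.* We may assume that $g=1$. We may also assume that $U'\le V_O$, since otherwise the answer is empty. If $|O|=1$, then $U$ has at most $Q$ images under $J$, and (A1) applies.

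Otherwise, partition $O$ into at least two blocks that $J$ permutes primitively. Let $Z$ be the kernel of this action. The image of $R$ is a nontrivial normal subgroup, so $[J:RZ]\le Q$ by (G1).

Put $R_1=R\cap Z\trianglelefteq J$, and let $O_1,\dots,O_s$ be its orbits on $O$. Each has size at most $|O|/2$. Let $Z_1$ be the kernel of $Z$ on $\{O_1,\dots,O_s\}$, so that $R_1\trianglelefteq Z_1$.

Since $[R,Z]\le R_1$, the group induced by $Z$ on $\{O_1,\dots,O_s\}$ centralises the transitive group induced by $R$. It is therefore semiregular. Hence $[Z:Z_1]\le n$, and
$$[J:RZ_1]\le nQ.$$

Let $h$ run over a right transversal of $RZ_1$ in $J$. As $R$ fixes $U$,
$$\operatorname{Tr}_J(U,U')=\bigcup_h R\cdot\operatorname{Tr}_{Z_1}(U,U'^{\,h^{-1}})\cdot h .$$
It remains to compute $\operatorname{Tr}_{Z_1}(U,U'')$ for each $U''=U'^{\,h^{-1}}$.

Put $I_j=O_1\cup\dots\cup O_j$ and $C_j=\operatorname{Tr}_{Z_1}(U_{I_j},U''_{I_j})$. Then $C_0=Z_1$, and we want $C_s$. If $C_{j-1}$ is empty, so is $C_j$. Otherwise $C_{j-1}$ is a coset of the stabiliser of $U_{I_{j-1}}$ in $Z_1$.

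This stabiliser preserves $O_j$ and contains $R_1$ as a normal subgroup. Moreover $R_1$ is transitive on $O_j$ and fixes $U_{O_j|I_{j-1}}$. A recursive call therefore finds the elements of $C_{j-1}$ that take $U_{O_j|I_{j-1}}$ to $U''_{O_j|I_{j-1}}$. If there are any, Lemma 4.1 then gives $C_j$.

Each call makes at most $n^2Q$ recursive calls, and at most as many uses of Lemma 4.1. The depth is at most $\log n$. So there are $2^{O(\log^3n)}$ calls in total, and the time bound follows. ∎

**Proposition 4.3.** *Let $R\trianglelefteq M$, and let $U\le V$ be $R$-invariant. List the $R$-orbits on $\mathcal B$ as $O_1,\dots,O_t$, and put $I_j=O_1\cup\dots\cup O_j$. If each $I_j$ has at most $\kappa$ images under $M$, then $M_U$ can be computed in time $\kappa\cdot2^{O(\log^9n)}$.*

*Proof.* The images of each $I_j$ can be listed in a search tree in time $\kappa n^{O(1)}$. For each image $I'$ of $I_j$ we compute
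$$C_j(I')=\{g\in M: I_j^g=I',\ (U_{I_j})^g=U_{I'}\}.$$
For all other $I'$ this set is empty. We have $C_0(\emptyset)=M$ and $C_t(\mathcal B)=M_U$.

Split $C_j(I')$ according to the image $O'$ of $O_j$, which is an $R$-orbit contained in $I'$. For each such $O'$ do the following, stopping if the set becomes empty.

1. Use (A1) to find the elements of $C_{j-1}(I'\setminus O')$ that take $O_j$ to $O'$. They form a coset of the stabiliser $J$ of $(I_{j-1},U_{I_{j-1}},O_j)$, and $R\trianglelefteq J$.
2. Use Proposition 4.2 to keep those that take $U_{O_j|I_{j-1}}$ to $U_{O'|I'\setminus O'}$.
3. Use Lemma 4.1 to keep those that take $U_{I_j}$ to $U_{I'}$.

The union of the results is $C_j(I')$. There are at most $\kappa n^2$ triples $(j,I',O')$. ∎

## 5. Nonabelian chief factors

**Proposition 5.1.** *Let $K/L$ be a nonabelian chief factor of $M\le S_n$. Let $L\le G\le M$, and suppose that $K\not\le G$ and $R=GK\trianglelefteq M$. In time $Q^{O(1)}$ we can find an $M$-set of size $Q^{O(1)}$ on which $G$ and $R$ have different orbit partitions.*

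*Proof.* Write $K/L=T_1\times\dots\times T_t$ with the $T_i$ simple. Let $M_i$ be the stabiliser of $T_i$ in $M$, and put
$$G_i=G\cap M_i,\qquad R_i=R\cap M_i=G_iK\trianglelefteq M_i.$$
For each $i$, choose a series from $K$ to $R_i$ whose factors are chief factors of $M_i$. Let $\mathcal T_i$ consist of $T_1,\dots,T_t$ and the simple direct factors of the nonabelian factors in this series.

Let $X_i$ be the disjoint union of the sets of marked elements of the members of $\mathcal T_i$. Then $M_i$ acts on $X_i$ by conjugation, and $|X_i|\le n^2Q$.

**Claim.** There exist $i$ and $z\in X_i^4$ with $z^{G_i}\ne z^{R_i}$.

Granting the claim, find $i$ and $z$ by exhaustive search, and let $S=(M_i)_z$. Then $[M:S]\le t|X_i|^4=Q^{O(1)}$. Take $r\in R_i$ with $z^r\notin z^{G_i}$. If $Sr=Sg$ with $g\in G$, then $g\in G_i$ and $z^g=z^r$, which is impossible. So the right cosets of $S$ form the required $M$-set.

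Suppose that the claim is false. Then, for every $i$, the groups $G_i$ and $R_i$ have the same orbits on $X_i^4$, and hence on $X_i^2$.

*Step 1: for every $i$, the group $G_i$ induces all inner automorphisms of $T_i$.*

If $|T_i|\le Q$, apply the assumption to a generating pair of $T_i$.

Otherwise $T_i=A_m$ with $m\ge9$. For distinct points $a_1,\dots,a_6$, the four $3$-cycles $(a_1\,a_2\,a_j)$ with $3\le j\le6$ determine the tuple $(a_1,\dots,a_6)$. The group $K$ permutes these quadruples of $3$-cycles transitively, so $G_i$ does too. Hence $G_i$ induces a $6$-transitive subgroup of $\operatorname{Aut}(T_i)=S_m$. By (G3), this subgroup contains $A_m$.

Now choose $i$ such that $T=T_i$ is not contained in $G/L$.

*Step 2: there are $T'\in\mathcal T_i$, centralised by $T$, and an isomorphism $\phi:T'\to T$ that commutes with every element of $G_i$ normalising $T'$.*

Put $D=(G\cap K)/L$. Its projection to $T_j$ is $G_j$-invariant, so by Step 1 it is trivial or onto.

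Suppose that $D$ projects onto $T$. Since $T\not\le D$, (G4) gives $j\ne i$ such that the projection of $D$ to $T_j\times T$ is the graph of an isomorphism $\phi$. As $G$ normalises $D$, we may take $T'=T_j$.

Suppose instead that $D$ projects trivially to $T$. Then $G\cap K$ centralises $T$. So the action of $G_i$ on $T$ extends to a homomorphism
$$\theta:R_i=G_iK\to\operatorname{Aut}(T)$$
that is trivial on $K$. By Step 1, its image contains $\operatorname{Inn}(T)$.

Let $A/B$ be the lowest factor in the chosen series from $K$ to $R_i$ with $\theta(A)\ne1$. Then $\theta(A)$ is a nontrivial normal subgroup of an almost simple group, so it contains $\operatorname{Inn}(T)$. It is also a quotient of $A/B$, which is a direct power of a simple group. It follows that $A/B$ is nonabelian, and that $\theta$ maps one of its simple factors $T'$ isomorphically onto $\operatorname{Inn}(T)$.

Identify $\operatorname{Inn}(T)$ with $T$, and let $\phi$ be this isomorphism. It has the required commuting property because $\theta(x^g)=\theta(x)^{\theta(g)}$. Also $T$ centralises $T'$, because $K\le B$.

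*Step 3: a contradiction.* Take a marked element $x\in T'$. Then $\phi(x)$ is marked. Choose $u\in K$ such that $uL\in T$ does not commute with $\phi(x)$. Then
$$(x,\phi(x))^u=(x,\phi(x)^u).$$
By assumption, some $g\in G_i$ has the same effect on this pair. Since $g$ fixes $x$, it normalises $T'$. By Step 2 it then fixes $\phi(x)$, contradicting the choice of $u$. ∎

## 6. The normaliser algorithm

**Proposition 6.1.** *Let $G\le M\le S_n$, with $G$ not normal in $M$. In time $2^{O(\log^9n)}$ we can find one of the following:*

**(i)** *a group $M'$ with $N_M(G)\le M'<M$;*

**(ii)** *a group $R$ with $G\le R\trianglelefteq M$, a block module $V$ for $M$, and an $R$-invariant subspace $U\le V$ with $N_M(G)\le M_U<M$.*

*Proof.* Compute the chief series of Lemma 2.2. The product of $G$ with its top term is normal in $M$, and the product with its bottom term is not. So there is a factor $K/L$ in the series such that $R=GK$ is normal in $M$ and $G^*=GL$ is not.

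We have $N_M(G)\le N_M(G^*)<M$ and $K\not\le G^*$. There are three cases.

*Case 1: $K/L$ is nonabelian.* Let $D$ be the normal closure of $G^*$ in $M$. Then $G^*<D\le G^*K$, so $D=G^*(D\cap K)$. Hence the normal subgroup $D\cap K$ strictly contains $L$. It therefore equals $K$, and $D=R$.

Apply Proposition 5.1 to $G^*$ to obtain an $M$-set $Y$. Use (A3) to compute the stabiliser $M'$ of the partition of $Y$ into $G^*$-orbits. This takes time $2^{O(\log^6n)}$, and $N_M(G^*)\le M'$.

Suppose that $M'=M$. Then the elements fixing every $G^*$-orbit setwise form a normal subgroup of $M$ containing $G^*$, and hence containing $R$. This contradicts the choice of $Y$. So we have outcome (i).

*Case 2: $K/L$ is abelian and $G^*\cap K=L$.* Write $W=K/L$ additively. Let $\mathcal Z$ be the vector space of derivations, that is, of maps $\delta:R\to W$ with $\delta(xy)=\delta(x)^y+\delta(y)$. The group $M$ acts linearly on $\mathcal Z$ by
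$$\delta^h(x)=\delta(hxh^{-1})^h.$$

Define $\delta_0(gu)=uL$ for $g\in G^*$ and $u\in K$. This is a well-defined derivation, and its zero set is $G^*$. Its image $\delta_0^h$ is the derivation defined in the same way from $(G^*)^h$. Therefore
$$M_{\delta_0}=N_M(G^*).$$

A derivation is determined by its values on generators of $R$, and it can be evaluated along a straight-line program. So $\dim\mathcal Z=n^{O(1)}$, and we can construct the submodule generated by $\delta_0$ in polynomial time. Theorem C computes $N_M(G^*)$, giving outcome (i).

*Case 3: $K/L$ is abelian and $G^*\cap K>L$.* Now $(G^*\cap K)/L$ is a nonzero proper subspace of the irreducible $M$-module $K/L$. It is invariant under $K$ and under $N_M(G^*)$, and so in particular under $R$. It is not invariant under $M$.

Lemma 2.2 identifies $K/L$ with a subquotient $V'/V''$ of a block module $V$. The preimage $U$ of our subspace in $V'$ gives outcome (ii). ∎

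### Proof of Theorem A

By (A3), it suffices to compute $\{g\in S_n:G^g=G'\}$ and intersect it with $H$. The normaliser is the case $G'=G$.

If the multisets of orbit lengths of $G$ and $G'$ differ, this set is empty. Otherwise, conjugate $G'$ so that it has the same orbits as $G$. The common fixed points may be permuted arbitrarily, so we delete them. If no points remain, we are done.

Let $P$ be the stabiliser of the orbit partition in the symmetric group. Put
$$\Gamma=G\times G'\ \le\ M_0=P\wr C_2,$$
acting on two copies $\Omega_1,\Omega_2$ of the domain.

The elements of $N_{M_0}(\Gamma)$ that preserve $\Omega_1$ form the direct product of the normalisers of $G$ and $G'$ in the symmetric group. An element interchanging $\Omega_1$ and $\Omega_2$ exists exactly when $G$ and $G'$ are conjugate, and it supplies a conjugating permutation. So it suffices to compute $N_{M_0}(\Gamma)$.

Start with $M=M_0$. While $\Gamma$ is not normal in $M$, apply Proposition 6.1 to $\Gamma$, and replace $M$ by $M'$ or $M_U$. Throughout we have $\Gamma\le N_{M_0}(\Gamma)\le M$. After $O(n^2)$ rounds, $M=N_{M_0}(\Gamma)$.

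It remains to compute $M_U$ in outcome (ii). The index set $\mathcal B$ of the block module partitions an orbit $\Delta$ of $M$. Since $\Gamma\le M\le M_0$, the set $\Delta$ is a union of $\Gamma$-orbits of equal length. At most $k$ of these lie in each $\Omega_i$.

Let $\mathcal O$ be the set of $R$-orbits on $\mathcal B$. The natural surjection $\Delta\to\mathcal O$ is $M$-equivariant. It is constant on $\Gamma$-orbits, because $\Gamma\le R$. Let $M^+$ be the subgroup of $M$ preserving $\Omega_1$, which has index at most $2$. Every $M^+$-orbit on $\mathcal O$ is the image of a subset of $\Delta\cap\Omega_1$ or of $\Delta\cap\Omega_2$. So it has at most $k$ elements.

List $\mathcal O$ one $M^+$-orbit after another. Each initial segment then has at most $2^k$ images under $M^+$, and at most $2^{k+1}$ under $M$. Proposition 4.3 computes $M_U$ in time $2^{k+O(\log^9n)}$. ∎

### Proof of Theorem B

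Run the same algorithm, but treat outcome (ii) as follows. The block module $V$ is a quotient of a permutation module $\mathbb F_p^Y$, with $|Y|=n^{O(1)}$ and $p\le n$. Let $C\le\mathbb F_p^Y$ be the preimage of $U$. Then $M_U$ is the preimage in $M$ of the permutation automorphism group $\operatorname{Aut}(C)\le\operatorname{Sym}(Y)$. By (A3), it suffices to compute $\operatorname{Aut}(C)$.

This takes polynomially many code equivalence queries [5], in analogy with Mathon's result for graphs [20]. We include the short argument.

Call two coordinates *twins* if they agree in every codeword. Any permutation within twin classes is an automorphism. We test whether some automorphism takes a tuple $(y_1,\dots,y_s)$ of distinct coordinates to another such tuple $(y'_1,\dots,y'_s)$.

The two tuples must have the same pattern of twins. If they do, extend $C$ by appending $a|Y|$ copies of coordinate $y_a$, for each $y_a$ that has no earlier twin in its tuple. Form a second extension from the $y'_a$ in the same way.

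An equivalence between the two extensions preserves twin classes and their sizes. So it matches the class of $y_a$ with that of $y'_a$, and it preserves the original size of every class. After permuting twins, it restricts to the required automorphism. Conversely, such an automorphism extends to an equivalence.

With this test, we build transversals for a point stabiliser chain of $\operatorname{Aut}(C)$ one coordinate at a time, using $O(|Y|^4)$ queries. This proves the first assertion of the theorem. In particular, problems 1–3 reduce to problem 4.

For the converse reductions, let a code $C\le\mathbb F_p^m$ act on $\{1,\dots,m\}\times\mathbb F_p$ by
$$(i,a)^c=(i,a+c_i),$$
and call the resulting group $G_C$. Two codes $C,C'$ are equivalent exactly when $G_C$ and $G_{C'}$ are conjugate under $H=S_m$, acting on the first coordinate.

This can be read off from $N_{H\wr C_2}(G_C\times G_{C'})$, so problem 4 reduces to problem 1. Problem 1 reduces to problem 2 by (A3).

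Finally, a permutation conjugating $G_C$ to $G_{C'}$ permutes the nontrivial orbits. It is affine on each of them, because it conjugates translations to translations. Hence $G_C$ and $G_{C'}$ are conjugate in $S_{mp}$ exactly when $C$ and $C'$ differ by a permutation and nonzero scalings of the coordinates. Code equivalence reduces to this monomial version in polynomial time [9]. So problem 4 reduces to problem 3. ∎

### Two remarks

**Groups without abelian composition factors.** In Case 3 of Proposition 6.1, the group $(G^*\cap K)/L\cong(G\cap K)/(G\cap L)$ is a nontrivial abelian normal section of $G$. If $G$ has no abelian composition factor, this case never occurs. The normaliser problem for such groups is therefore solvable in time $2^{O(\log^9n)}$, whatever the number of orbits.

**The dependence on $k$.** The group $G_C$ has $k\le m$. Over a fixed prime field, Theorem A thus recovers the deterministic bound $2^{m+o(m)}$ for code equivalence and its monomial version [3, 6]. Replacing $2^k$ by $2^{o(k)}$ in Theorem A would give a subexponential algorithm for both.

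## References

1. M. Aschbacher and R. Guralnick, Some applications of the first cohomology group, *J. Algebra* 90 (1984), 446–460.
2. L. Babai, Graph isomorphism in quasipolynomial time, *STOC 2016*; arXiv:1512.03547.
3. L. Babai, P. Codenotti, J. A. Grochow and Y. Qiao, Code equivalence and group isomorphism, *SODA 2011*.
4. L. Babai, E. M. Luks and Á. Seress, Permutation groups in NC, *STOC 1987*.
5. J.-F. Biasse, A. V. Hostetler and A. Jaindungarwal, Code equivalence and automorphism problems for codes, arXiv:2609.25483.
6. H. Bennett et al., Asymptotic improvements to provable algorithms for the code equivalence problem, 2025.
7. P. J. Cameron, Finite permutation groups and finite simple groups, *Bull. London Math. Soc.* 13 (1981), 1–22.
8. M. S. Chang and C. M. Roney-Dougal, Primitive normalisers in quasipolynomial time, arXiv:2106.01886.
9. M. Cheraghchi, N. Shagrithaya and A. Veliche, Reductions between code equivalence problems, *ISIT 2025*.
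10. S. P. Glasby and M. C. Slattery, Computing intersections and normalizers in soluble groups, *J. Symbolic Comput.* 9 (1990), 637–651.
11. R. M. Guralnick, A. Maróti and L. Pyber, Normalizers of primitive permutation groups, *Adv. Math.* 310 (2017), 1017–1063.
12. H. A. Helfgott, with J. Bajpai and D. Dona, Graph isomorphisms in quasi-polynomial time, arXiv:1710.04574.
13. A.-L. Horlemann, A. Mazumder, M. Schaller and V. Weger, A survey on code equivalence: the state-of-the-art and open questions, arXiv:2607.12870.
14. W. M. Kantor and E. M. Luks, Computing in quotient groups, *STOC 1990*.
15. E. M. Luks, Isomorphism of graphs of bounded valence can be tested in polynomial time, *J. Comput. System Sci.* 25 (1982), 42–65.
16. E. M. Luks, Permutation groups and polynomial-time computation, in *Groups and Computation*, DIMACS 11, AMS, 1993, 139–175.
17. E. M. Luks, Hypergraph isomorphism and structural equivalence of Boolean functions, *STOC 1999*.
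18. E. M. Luks and T. Miyazaki, Polynomial-time normalizers, *Discrete Math. Theor. Comput. Sci.* 13:4 (2011), 61–96.
19. A. Maróti, On the orders of primitive groups, *J. Algebra* 258 (2002), 631–640.
20. R. Mathon, A note on the graph isomorphism counting problem, *Inform. Process. Lett.* 8 (1979).
21. L. Pyber, Asymptotic results for permutation groups, in *Groups and Computation*, DIMACS 11, AMS, 1993, 197–219.
22. C. M. Roney-Dougal and S. Siccha, Normalisers of primitive permutation groups in quasipolynomial time, *Bull. London Math. Soc.* 52 (2020), 358–366.
23. L. Rónyai, Computing the structure of finite algebras, *J. Symbolic Comput.* 9 (1990), 355–373.
24. L. L. Scott, Representations in characteristic $p$, *Proc. Sympos. Pure Math.* 37 (1980), 319–331.
25. Á. Seress, *Permutation Group Algorithms*, Cambridge University Press, 2003.
26. D. Wiebking, Normalizers and permutational isomorphisms in simply-exponential time, *SODA 2020*; arXiv:1904.10454.
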